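\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\uc}{\operatorname{uc}}

\begin{document}

\title{\sc The Complexity of Finding Small Triangulations of Closed $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that computing the least number of tetrahedra needed to triangulate a closed $3$-manifold is NP-hard. This remains true for orientable hyperbolic manifolds, and for approximation within some fixed factor greater than one.
\end{abstract}

\section{Introduction}

A {\em triangulation} $T$ of a compact $3$-manifold $M$ is a way of building $M$ from finitely many tetrahedra by gluing faces in pairs with affine maps. As is customary in $3$-manifold topology, it need not be a simplicial complex. Its {\em size} $|T|$ counts the tetrahedra, and $\Delta(M)$ denotes the least possible size. We ask how hard it is to compute $\Delta(M)$ when a closed manifold $M$ is presented by an arbitrary triangulation.

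The number $\Delta(M)$ is the standard measure of how complicated a $3$-manifold is. With three exceptions it equals Matveev's complexity for closed orientable irreducible manifolds \cite{Mat}, and the censuses of $3$-manifolds are ordered by it. It is computable in the orientable case, because the homeomorphism problem is decidable \cite{Kup}. It has been determined exactly for some special infinite families, such as certain lens spaces \cite{JRT}, and up to constant factors for hyperbolic manifolds that fiber with a given fiber \cite{LP}.

Below, De Loera and Richter-Gebert \cite{BDR} proved that minimizing the size of a triangulation of a convex $3$-polytope is NP-hard. In their setting the vertices are prescribed and the tetrahedra are straight, and their gadgets work by obstructing lines of sight. Among their motivations was the topological minimization problem of Sleator, Tarjan and Thurston \cite{STT}, where no such obstruction is available. Recently Dorfer \cite{Dor} proved NP-hardness for the flip distance between two triangulations of a convex polygon, and Tillmann and Tsvietkova \cite{TT} for the number of elementary moves between two triangulations of a $3$-manifold. In these problems both triangulations are part of the input. Knot genus in a $3$-manifold \cite{AHT} and Heegaard genus \cite{BDS} are also NP-hard. As far as we know, no hardness result was available for $\Delta(M)$ itself. We prove:

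\begin{theorem}\label{main}
There is a constant $\varepsilon>0$ for which the following problem is NP-hard. Given a triangulation of a closed, connected, orientable hyperbolic $3$-manifold $M$ and an integer $K$, distinguish $\Delta(M)\le K$ from $\Delta(M)>(1+\varepsilon)K$.
\end{theorem}

\begin{corollary}\label{maincoro}
\begin{enumerate}
\item It is NP-hard to decide whether a closed $3$-manifold has a triangulation of size at most $K$. Unless $P=NP$, there is no polynomial time approximation scheme for smallest triangulations.
\item The same holds for Matveev's complexity and for one-vertex triangulations.
\end{enumerate}
\end{corollary}

The proof is a transformation from MAX-CUT, and it rests on two ideas.

The first is to store a bit in a tiling. A regular ideal cube in hyperbolic space splits in two ways into five regular ideal tetrahedra, and the choice in one cube determines the choice in its neighbors. For each vertex of a graph $G$ we build a large {\em layer} that is very nearly tiled by such cubes. Regular ideal tetrahedra have maximal volume, and we show that for this reason a small triangulation must copy one of the two splittings in most places. For each edge of $G$ we join the two layers by many {\em switches}. The splittings fit together at a switch exactly when the two bits differ.

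The second idea deals with the number of extra tetrahedra needed at a switch where the bits agree. We do not know this number, and we never compute it. We define it as the optimum $\omega$ of one fixed extension problem. To see that a smallest triangulation really pays $\omega$ at most such switches, we cut them out and put in standard pieces. This produces a triangulation of a {\em different} hyperbolic manifold of the same volume, and we apply the volume bound to that manifold.

The volume bound is due to Gromov and Thurston \cite[Chapter 6]{Thu}, and it is also the tool of \cite{STT}. Let $v_3$ be the volume of a regular ideal tetrahedron. Let $T$ triangulate a closed orientable hyperbolic manifold $M$, and lift it to a triangulation $\widetilde T$ of $\HH$. The {\em hull} of $\tau\in\widetilde T$ is the convex hull of its vertices. Map each tetrahedron onto its hull, using barycentric coordinates in the hyperboloid model. Call $\tau$ {\em positive} or {\em negative} if this map preserves or reverses orientation, and set $\operatorname{sign}\tau=\pm1$ accordingly; the sign is $0$ if the hull is flat. The {\em deficiency} of $\tau$ and the {\em excess} of $T$ are
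\[
d(\tau)=1-\operatorname{sign}\tau\cdot\frac{\vol(\mbox{hull of }\tau)}{v_3},
\qquad D(T)=|T|-\frac{\vol M}{v_3}.
\]

\begin{lemma}\label{volume}
\begin{enumerate}
\item Almost every point of $\HH$ lies in exactly one more positive hull than negative hulls. Moreover $d(\tau)\ge0$ and $D(T)=\sum_{\tau\in T}d(\tau)$.
\item A sequence of geodesic tetrahedra whose volumes tend to $v_3$ converges, after applying isometries, to a regular ideal tetrahedron. Here convergence means convergence of the vertices in the closed ball.
\end{enumerate}
\end{lemma}

\begin{proof}
Every nonflat geodesic tetrahedron lies in an ideal one: prolong the rays from an interior point through the vertices. The volume of an ideal tetrahedron is a continuous function on the closed triangle of possible dihedral angles, with a unique maximum at the regular shape \cite[Chapter 7]{Thu}. Hence $d(\tau)\ge 0$. The maps onto the hulls descend to a map $M\to M$ homotopic to the identity. It has degree one, which gives the rest of (1).

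In (2), the enclosing ideal tetrahedra converge after isometries to a regular one. The given tetrahedra miss a vanishing part of their volume, so they have the same limit.
\end{proof}

Section \ref{blocks} prepares the geometric and topological ingredients. Section \ref{transformation} builds the manifold of a graph, bounds its $\Delta$ from both sides, and proves Theorem \ref{main}. Section \ref{conclusions} contains the proof of the corollary and some open questions.

\section{Basic Building Blocks}\label{blocks}

\subsection{The Two Crystals}

Let $\zeta=e^{i\pi/3}$ and $L=\Z+\Z\zeta$. The lattice $L$ is the vertex set of a tiling of $\mathbb C$ by equilateral triangles. In the upper half-space model, place a hemisphere of radius $1/\sqrt2$ about each $z\in L$. Hemispheres at neighboring points are orthogonal, and all other pairs are disjoint. The region $P_\infty$ above all of them is therefore a right-angled polyhedron. It has a compact hexagonal facet $F_z$ for each $z\in L$ and a vertex above each triangle.

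The reflections $r_z$ in the facets generate a right-angled Coxeter group $W$, and the polyhedra $gP_\infty$, $g\in W$, tile $\HH$. Each tile has one ideal point $g(\infty)$. The ideal points of the eight tiles at a vertex $o$ span a regular ideal cube with center $o$, whose midplanes are the three facet planes through $o$. These cubes also tile $\HH$; the two tilings are the dual honeycombs $\{6,3,4\}$ and $\{4,3,6\}$ of \cite{Cox}. The corners of the cubes at $\infty$ lie over the triangles of $L$.

A cube has two {\em splittings} into five tetrahedra. Choose four pairwise nonadjacent corners, called {\em central}, and take their convex hull and the four remaining pieces. In a regular ideal cube all five tetrahedra are regular, so the cube has volume $5v_3$.

A {\em crystal} is a face-to-face tiling of $\HH$ by regular ideal tetrahedra. It is determined by any one of its tetrahedra, and its symmetry group is discrete. Declaring the corners $g(\infty)$ central for all even $g$, or for all odd $g$, gives two crystals $\cC_0$ and $\cC_1$. (This pair of subdivisions of a cubical tiling is also used in \cite{FGGTV}.) Both are invariant under the even subgroup $W^+$ and under the translations by $L$.

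\begin{lemma}\label{two}
The only crystals invariant under $W^+$ are $\cC_0$ and $\cC_1$.
\end{lemma}

\begin{proof}
Let $o$ be a vertex of $P_\infty$. The half-turns about the three edge lines through $o$ generate a four-group $V\subset W^+$. In an invariant crystal, $V$ preserves the tetrahedron, triangle or edge that contains $o$ in its relative interior.

It is not a triangle, since a triangle is preserved by only six orientation-preserving isometries. If it were an edge, it would be the axis of an element of $V$, say the line through $F_z\cap F_{z'}$. Let $y,y'$ be the two common neighbors of $z$ and $z'$. Then $r_yr_{y'}$ is a nontrivial translation along that line, whereas an edge of a crystal has a finite stabilizer.

So $V$ preserves a regular tetrahedron. Its center is $o$ and its twofold axes are the three edge lines. Thus it is one of the two central tetrahedra of the cube at $o$.
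\end{proof}

The group $W^+$ has torsion, and we need the same conclusion from elements that will give closed loops in a manifold. For an odd prime $p$, let $E$ be the vector space over $\Z/2$ with basis $b_i$, $i\in\Z/p$. Give $z\in L$ the {\em color}
\[
b(z)=b_{\,2\operatorname{Re}z \bmod p}.
\]
Neighboring points have different colors, and any $p$ consecutive points on a line of the triangular tiling carry all colors. The rule $r_z\mapsto b(z)$ defines a homomorphism $W\to E$.

\begin{lemma}\label{rigid}
There are an odd prime $p$ and a finite subset $J$ of the kernel of $W\to E$ such that $\cC_0$ and $\cC_1$ are the only crystals invariant under $J$.
\end{lemma}

\begin{proof}
We first show that two loxodromic isometries $g,g'$ with no common fixed point preserve only finitely many crystals. A crystal has an invariant family of disjoint horoballs, outside of which every point is boundedly close to the center of a tetrahedron. Since $g$ preserves no horoball, a given point $x$ has depth at most $d(x,gx)$ in this family. Hence the invariant crystals form a compact set. It is also discrete. Indeed, if $\cC$ and $a_n\cC$ are invariant and $a_n\to1$, then $a_n^{-1}ga_n$ and $a_n^{-1}g'a_n$ lie in the discrete symmetry group of $\cC$. So $a_n$ eventually commutes with $g$ and $g'$, and then $a_n=1$.

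The commutator subgroup $W'$ contains such a pair $g,g'$, of the form $(r_zr_{z'})^2$ with $z,z'$ nonadjacent. So the set $Q$ of $W'$-invariant crystals is finite. Both $W$ and the translations by $L$ act on $Q$. Choose $\ell\ge1$ such that $\ell L$ acts trivially. Then $r_z$ and $r_{z+\ell y}$ act alike on $Q$ for all $y\in L$.

Let $p$ be an odd prime not dividing $\ell$. For any $z,z'$ there is $y$ with $b(z'+\ell y)=b(z)$. The element $r_zr_{z'+\ell y}$ lies in the kernel and acts on $Q$ like $r_zr_{z'}$. The kernel also contains $W'$. So a crystal invariant under the kernel lies in $Q$, is invariant under $W^+$, and equals $\cC_0$ or $\cC_1$. For $J$ take $g$, $g'$ and, for each further crystal preserved by both, a kernel element that moves it.
\end{proof}

We fix $p$ and $J$ from now on, and a number $\rho$ such that the elements of $J$ are words in the $r_z$ with $|z|\le\rho$.

\subsection{The Pipe}

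To obtain closed manifolds we replace $P_\infty/wL$ by a Dehn filling, which can be written down with a spiral circle pattern.

\begin{lemma}\label{pipe}
For every large integer $w$ there is a compact hyperbolic solid torus $P_w$, the {\em pipe}, with right-angled polyhedral boundary and these properties.
\begin{enumerate}
\item Its facets are hexagons $F_z$, $z\in L/wL$, adjacent as in $P_\infty$. The curve through $F_0,F_1,\dots,F_w=F_0$ is a meridian.
\item The translations of $L/wL$ are induced by orientation-preserving isometries, and $z\mapsto-\bar z$ by an orientation-reversing one.
\item Its universal cover is a polyhedron $\widetilde P_w\subset\HH$. Suitably placed, it converges to $P_\infty$ facet by facet as $w\to\infty$, and $\vol P_w=(\frac54+o(1))\,v_3w^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $h>0$ by $\cosh h=\cos(\pi/w)/\cos(2\pi/w)$, and put
\[
\lambda(j+k\zeta)=\exp\big(2\pi i(j+k/2)/w-kh\big).
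\]
Let $O$ be the circle with center $1$ and squared radius $1-\cos(2\pi/w)$. The circles $O$ and $e^{i\alpha-t}O$ are orthogonal exactly when $\cos\alpha/\cosh t=\cos(2\pi/w)$. Hence $\lambda(z)O$ and $\lambda(z')O$ are orthogonal for neighbors $z,z'$.

Since $h\sim\sqrt3\,\pi/w$, the similarity $x\mapsto w(x-1)/2\pi i$ makes this circle pattern converge, on bounded sets, to the one defining $P_\infty$. The pattern looks the same from each of its circles. So for large $w$ no other pairs of disks meet, and the disks cover $\mathbb C\setminus\{0\}$.

Let $\widetilde P_w$ be the region above the corresponding hemispheres. It is a convex neighborhood of the vertical axis over $0$, and its quotient $P_w$ by multiplication with $\lambda(w\zeta)$ is a compact solid torus. Since $\lambda(w)=1$ we get (1). The maps in (2) are multiplication by $\lambda(z)$ and complex conjugation. Finally, $\vol P_w$ is $w^2$ times the volume of the cone from $\infty$ over one facet. In $P_\infty$ this cone has the volume of two octants of a cube, which is $5v_3/4$.
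\end{proof}

\subsection{Recognizing a Surface}

Volume will only tell us where a triangulation lies up to homotopy. The following consequence of Waldhausen's work turns this into information that allows cutting and pasting.

\begin{lemma}\label{isotopy}
Let $S$ be a closed orientable incompressible surface, possibly disconnected, in a closed orientable hyperbolic $3$-manifold $M$. Suppose that no component of $M$ cut along $S$ is an $I$-bundle. If an embedding $\iota:S\to M$ is homotopic to the inclusion, then $g\circ\iota$ is the inclusion for some homeomorphism $g$ of $M$ isotopic to the identity.
\end{lemma}

\begin{proof}
Let $S_1,S_2,\dots$ be the components. The group $\pi_1S_j$ fixes exactly one edge of the tree dual to the preimage of $S$ in $\HH$. Otherwise it fixes two edges at one vertex. The corresponding cover of a complementary piece then has two closed boundary components that are homologous up to sign, so it is compact. But a compact orientable irreducible manifold with a closed surface group of finite index is an $I$-bundle \cite[Theorem 10.6]{Hem}.

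Suppose that $\iota$ is already the inclusion on $S_1,\dots,S_{j-1}$. Since $\pi_1S_j$ fixes none of their edges, $\iota|S_j$ is homotopic to the inclusion in their complement. Homotopic closed incompressible surfaces in an irreducible manifold are isotopic \cite[Corollary 5.5]{Wal}, so we can move $\iota(S_j)$ onto $S_j$ within this complement. The resulting homeomorphism of $S_j$ acts on $\pi_1S_j$ as conjugation by an element of $\pi_1M$. That element preserves the unique fixed edge, so it lies in $\pi_1S_j$. Hence the homeomorphism is isotopic to the identity, which completes the induction step.
\end{proof}

\section{The Transformation from MAX-CUT}\label{transformation}

Let $G$ be a connected graph with $N$ vertices and maximum degree at most $3$. Let $\uc(G)$ be the least number of edges $uv$ with $x_u=x_v$, over all assignments of bits $x_u$ to the vertices. There is a rational constant $0<\gamma<1$ such that, given $G$ and an integer $0\le m\le 3N/2$, it is NP-hard to distinguish
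\begin{equation}\label{gap}
\uc(G)\le m \qquad\mbox{from}\qquad \uc(G)\ge m+\gamma N.
\end{equation}
This is the gap form of the inapproximability of MAX-CUT in degree three \cite{AK,BK}. Connectedness is no restriction, because subdividing an edge twice and adding bridges do not change $\uc$. We label the edges greedily with $1,\dots,5$, so that edges with a common vertex get different labels.

\subsection{The Logical Manifold}

The construction has two parameters, to be fixed later independently of $G$: a multiple $R\ge\rho+p$ of $p$, and a large multiple $q$ of $5$. Put $w=6R(q+1)$. From now on $O(\cdot)$ and $o(\cdot)$ refer to $q\to\infty$ with $R$ fixed, and are uniform in $G$.

The {\em sites} are the points $s=6R(i+j\zeta)$ with $1\le i,j\le q$. The {\em box} of $s$ is the rhombus $s+[-3R,3R]+[-3R,3R]\zeta$. The boxes with a given $j$ form a {\em row}. We divide each row into {\em windows} of five consecutive boxes, so there are $q^2/5$ windows. The part of the torus $\mathbb C/wL$ outside the boxes is the {\em seam}. It has $O(q)$ triangles.

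A {\em switch} is a pair consisting of a site $6R(i+j\zeta)$ and an edge of $G$ whose label is $i$ modulo $5$. Thus each window contains one switch for each edge.

For $e\in E$ let $|e|\in\Z/2$ be the sum of its coordinates, and let $\bar e$ be its image under $b_i\mapsto b_{-i}$. Let $\varphi_s$ be the isometry of $P_w$ that induces $z\mapsto s-\overline{(z-s)}$. It preserves $F_s$, and $b(\varphi_sz)=\overline{b(z)}$.

\begin{definition}
The {\em logical manifold} $M$ consists of one pipe $(u,e)$ for each vertex $u$ of $G$ and each $e\in E$. The pipes with a given $u$ form {\em layer} $u$. They are glued as follows.
\begin{enumerate}
\item For a switch $(s,uv)$, glue the facet $F_s$ of $(u,e)$ to the facet $F_s$ of $(v,\bar e)$ by $\varphi_s$.
\item Glue every other facet $F_z$ of $(u,e)$ to the facet $F_z$ of $(u,e+b(z))$ by the identity.
\end{enumerate}
\end{definition}

Rule (2) is the usual construction of a manifold from a colored right-angled polyhedron \cite{Ves}. It puts four pipes around an edge and eight around a vertex. At a switch, $\varphi_s$ and $e\mapsto\bar e$ carry the gluings at the neighbors of $s$ in layer $u$ to those in layer $v$. So rule (1) is locally a doubling and has the same effect. Hence $M$ is a closed hyperbolic manifold. It is connected because $G$ is, and it is oriented by reversing the pipes with $|e|=1$. The pipes lift to the reflection tiling of $\HH$ by copies of $\widetilde P_w$.

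If we {\em undo} some switches, by using rule (2) there instead, we get another closed orientable hyperbolic manifold of the same volume, possibly disconnected.

\medskip\noindent{\em Cubes.} Remove an open tube about the core of each pipe. What remains of a pipe is homeomorphic to $P_\infty/wL$ with its cusp truncated, compatibly with the gluings. So the rest of $M$ is divided into truncated cubes, one for each vertex of the decomposition into pipes. The boundary of each tube is a copy of $\mathbb C/wL$ whose triangles are the corners of these cubes. The number of cubes is $c=2^{p-2}w^2N$, and by Lemma \ref{pipe}
\begin{equation}\label{vol}
\vol M/v_3=5c+o(q^2)N.
\end{equation}

A cube lies {\em over} a triangle in layer $u$ if it has a corner at this triangle in some pipe $(u,e)$. In the same way its square faces lie over edges. We give each layer its own copy of the boxes, making $q^2N$ boxes in all. Each of them belongs to at most one switch.

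A splitting of a cube has {\em phase} $x\in\Z/2$ in layer $u$ if its corners in the pipes $(u,e)$ are central exactly when $|e|=x$. Two cubes adjacent in layer $u$ put the same diagonal on their common square exactly when they have the same phase. A cube over a triangle at the site of a switch $(s,uv)$ has four corners in each of the two layers. Since $|\bar e|=|e|$, {\em each of its splittings has opposite phases in layers $u$ and $v$}. All other cubes lie over a single triangle in a single layer.

\medskip\noindent{\em Fences.} For a site $s$ and $p\le k\le 2R$, let $H_k$ be the regular lattice hexagon with center $s$ and side $k$. The {\em fence} of radius $k$ in layer $u$ is the closed surface formed by the truncated squares over $\partial H_k$ and the copies of the disk $H_k$ on the $2^p$ tubes of the layer. If the box belongs to no switch, the fence bounds the union $Y_k$ of the cubes over $H_k$. At a switch, the two fences together bound the union $X_k$ of the cubes over $H_k$ in both layers. We call $X_k$ a {\em chamber}. The cubed manifolds $X_k$ and $Y_k$ depend only on $k$.

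\begin{lemma}\label{fences}
A union $S$ of fences from distinct boxes satisfies the hypotheses of Lemma \ref{isotopy}.
\end{lemma}

\begin{proof}
A fence is two-sided. It meets each pipe of its layer in a disk whose boundary runs through the facets $F_z$, $z\in\partial H_k$. It is connected because $\partial H_k$ carries all colors. A component of its preimage in $\HH$ is the orbit of one such disk under the reflections in these $6k$ facets. The cycle $\partial H_k$ has no chords, so they generate the reflection group of a right-angled $6k$-gon, and the orbit is a plane. Hence the fence is incompressible.

Fix a side of the fence, and take two lattice points $z_1,z_2$ on that side, adjacent to $\partial H_k$ but not on it. The facets $F_{z_i}$ of the layer form a closed surface $\Phi_i$ disjoint from $S$. Consider a loop that leaves a pipe through $F_{z_i}$ and returns through a facet of the same color on $\partial H_k$. It can be drawn in the complementary piece on the chosen side, where it crosses $\Phi_i$ once and misses $\Phi_{3-i}$. So intersection numbers map the fundamental group of the piece onto $(\Z/2)^2$ and kill the group of the fence. The latter thus has index at least $4$, and the piece is not an $I$-bundle.
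\end{proof}

\subsection{Constructing a Small Triangulation}

A phase determines a triangulation of a fence. Halve each truncated square along its diagonal, and add to each half the three adjacent sectors of the disks, so that the centers of the disks become the vertices. Splitting all cubes of $Y_k$ in this phase and restoring the corners gives a {\em standard} triangulation of $Y_k$ with this boundary. Let $y_k$ be its size, which is the same for both phases.

Let $2y_k+\omega_k$ be the least size of a triangulation of $X_k$ that restricts to the triangulation of phase $0$ on both fences. Such triangulations exist, since a triangulation of the boundary of a compact $3$-manifold always extends. The symmetry $e\mapsto e+b_0$ shows that phase $1$ on both fences gives the same number.

Truncating the boundary vertices of such a triangulation gives a decomposition of $X_k$ that fits the split cubes outside. Adding one more ring of these cubes shows that $\omega_{k+1}\le\omega_k$. We put
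\[
\omega=\omega_{2R},\qquad C_0=\max(\omega_p,0)+1.
\]
Then $\omega$ is an integer, $\omega<C_0$, and $C_0$ does not depend on $R$. That $\omega$ is positive will be shown in Lemma \ref{positive}.

\begin{proposition}\label{upper}
$\Delta(M)\le 5c+\omega\,\frac{q^2}{5}\uc(G)+O(q)N$.
\end{proposition}

\begin{proof}
Take an optimal assignment $(x_u)$. At each of the $\frac{q^2}{5}\uc(G)$ switches with $x_u=x_v$, use an optimal triangulation of the chamber $X_{2R}$. Split all other cubes over the boxes with phase $x_u$ in layer $u$. This is consistent at the switches with $x_u\ne x_v$. The boxes cover a disk on each tube. So restoring the corners gives a triangulation of the union of the cubes over the boxes, of size at most $5c+\omega\frac{q^2}{5}\uc(G)$. Its boundary is triangulated like a fence, with $O(q)N$ triangles.

The rest of $M$ consists of the tubes and the cubes over the seam. On each tube, divide the disk covered by the boxes into its $O(q)$ sectors. Cut the tube along a meridian disk bounded by the real axis, which lies in the seam. After adding the diagonals of the boundary squares, we have a decomposition into polyhedral balls with $O(q)N$ edges and faces in total. It subdivides each triangle of the common boundary into four pieces. Insert a prism between each such triangle and its subdivided copy. Now cone every nontriangular face, and then every ball, from an interior point. This adds $O(q)N$ tetrahedra.
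\end{proof}

Together with (\ref{vol}), this shows that for large $q$ a smallest triangulation $T$ of $M$ satisfies
\begin{equation}\label{budget}
D(T)\le C_0\,q^2N.
\end{equation}

\subsection{Using the Logical Manifold}

We now start from a smallest triangulation $T$ of $M$ and recover a cut. Two more parameters enter, a large $r$ and a small $\eta>0$.

A tetrahedron $\tau\in\widetilde T$ {\em matches} a regular ideal tetrahedron $\sigma$ if $\tau$ is positive and its four vertices lie within Euclidean distance $\eta$ of the four vertices of $\sigma$, in the ball model centered at the center of $\sigma$. If $\tau$ matches some $\sigma$, we call it {\em plump}. We then choose one such $\sigma$, equivariantly, and call its center the {\em center} of $\tau$.

At each vertex $o$ of the tiling by copies of $\widetilde P_w$, take the regular ideal cube with center $o$ whose midplanes are the facet planes through $o$. Its corners correspond to the eight tiles at $o$, and hence to the corners of the truncated cube belonging to $o$. The ten tetrahedra of its two splittings are the {\em models} at $o$. As $w\to\infty$ the models converge to the tetrahedra of $\cC_0$ and $\cC_1$. In particular the vertices $o$ are separated by a distance independent of $w$.

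If $\tau$ matches $\sigma$, the volume of the symmetric difference of $\sigma$ and the hull of $\tau$ tends to $0$ with $\eta$. So for small $\eta$ and large $w$ the following hold:
\begin{itemize}
\item the hull of $\tau$ contains a ball of fixed radius about the center of $\sigma$;
\item the centers of $\tau$ and $\sigma$ are at distance less than $1$;
\item no tetrahedron matches two different models.
\end{itemize}
We always assume this, and we take $r$ so large that the centers of the models at $o$ lie within $r-1$ of $o$.

\begin{definition}\label{crystalline}
The cube at $o$ is {\em empty} if no plump tetrahedron has its center within distance $r$ of $o$. It is {\em crystalline} if one of its splittings has the following properties.
\begin{enumerate}
\item Each of its five models is matched by exactly one tetrahedron, and the other five models at $o$ are not matched.
\item Let $\tau$ match one of these models $\sigma$. Let $\sigma'$ be the model across a face of $\sigma$, in the same splitting or in the compatible splitting of the adjacent cube. Then the neighbor of $\tau$ across the corresponding face matches $\sigma'$, and the gluing identifies corresponding vertices.
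\end{enumerate}
A cube that is neither empty nor crystalline is {\em defective}.
\end{definition}

These notions descend to $M$. A cube that shares a square with a crystalline cube is not empty. If it is crystalline too, then the two splittings are compatible.

The next proof propagates one regular tetrahedron by reflections. This idea comes from Gromov's proof of Mostow rigidity \cite[Chapter 6]{Thu}; see \cite{FFM} for its use on triangulations.

\begin{lemma}\label{defects}
There are $C$ and $w_0$, depending only on $r$ and $\eta$, such that for $w\ge w_0$ at most $C\cdot D(T)$ cubes of $M$ are defective.
\end{lemma}

\begin{proof}
Call the cube at $o$ {\em $\delta$-quiet} if
\begin{itemize}
\item[(a)] every plump tetrahedron with center within $1/\delta$ of $o$, and each of its four neighbors, has deficiency at most $\delta$;
\item[(b)] negative hulls cover volume at most $\delta$ of the ball of radius $1/\delta$ about $o$.
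\end{itemize}
A ball of radius $1/\delta$ contains at most $n(\delta)$ vertices $o$, for some $n(\delta)$ independent of $w$. At most $D(T)/\delta$ tetrahedra of $T$ have deficiency above $\delta$, and the negative ones have total volume at most $v_3D(T)$. So all but $(5+v_3)\,n(\delta)D(T)/\delta$ cubes are $\delta$-quiet. It suffices to show that, for some $\delta$ and $w_0$, no $\delta$-quiet cube is defective.

Suppose not. Take a sequence of counterexamples with $\delta\to0$ and $w\to\infty$, in which $G$, $R$ and $T$ may vary. We pass to subsequences freely. Arrange that the tilings converge to the tiling by copies of $P_\infty$, with $o$ a vertex of $\widetilde P_w$ converging to a vertex of $P_\infty$.

The cube is not empty. By (a) and Lemma \ref{volume}(2), some tetrahedra of the triangulations converge to a regular ideal tetrahedron $\sigma_0$. Consider their neighbors across a given face. These have deficiency tending to $0$, and three of their vertices converge to those of a face of $\sigma_0$. By Lemma \ref{volume}(2) they converge to a regular ideal tetrahedron on this face. It lies on the other side, because two positive tetrahedra glued along a face lie on opposite sides of it. These neighbors are eventually plump, so the argument can be repeated. Thus each tetrahedron $\sigma$ of the crystal $\cC$ containing $\sigma_0$ is the limit of a sequence $\tau(\sigma)$.

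By Lemma \ref{volume}(1), almost every point in two positive hulls lies in a negative hull. By (b), therefore, two different positive tetrahedra cannot keep overlapping in a fixed ball. This has two consequences. First, $\tau(\sigma)$ is eventually unique. Second, any sequence of plump tetrahedra with bounded centers has a subsequence equal to some $\tau(\sigma)$.

Choose $y\in pL$ at distance more than $\rho$ from all sites. Since $R\ge\rho+p$, we can find it within a bounded distance of the triangle below $o$, so we may assume that it is constant along the sequence. Let $J_y$ be the conjugate of $J$ by the translation by $y$. Each of its words crosses only facets glued by rule (2), and its colors sum to zero. So the same word in the reflections of $\widetilde P_w$ is a deck transformation. Hence each $g\in J_y$ is a limit of symmetries of the triangulations $\widetilde T$. Applying these to $\tau(\sigma_0)$ gives plump tetrahedra converging to $g\sigma_0$. It follows that $g\sigma_0\in\cC$, so $g\cC=\cC$.

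By Lemma \ref{rigid}, $\cC$ is $\cC_0$ or $\cC_1$. So the $\tau(\sigma)$ eventually match the five models of one splitting at $o$ and the adjacent models, with the right gluings. Any tetrahedron matching a model at $o$ is one of the $\tau(\sigma)$, and none matches two models. So the cube is eventually crystalline, a contradiction.
\end{proof}

Call a triangle of a box {\em dirty} if a defective cube lies over it, and call a set of triangles {\em clean} if none of them is dirty. For $R\le k\le2R$, the {\em ring} of radius $k$ consists of the triangles with a vertex on $\partial H_k$. The {\em strips} of a box are its $R$ horizontal bands of triangles immediately above the site. Every strip crosses every ring, and a triangle lies in at most two rings and one strip.

Suppose a box has fewer than $R/4$ dirty triangles. Its {\em web} is the union of its clean rings and clean strips. The web is connected through edges, carries all colors, and contains at least $1/12$ of the box. So the cubes over it are connected through squares. Hence they are either all empty, or all crystalline with the same phase. In the second case we call the box {\em good} and give it this phase. All other boxes are {\em bad}.

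Any two good boxes have clean rings of a common radius and clean strips at a common height. In particular, consecutive good boxes in a row of a layer have the same phase.

\begin{lemma}\label{good}
For every $\beta>0$ one can choose $r$, $\eta$ and $R$ so that, for all large $q$ and all $G$, at most $\beta q^2N$ boxes are bad.
\end{lemma}

\begin{proof}
There are disjoint embedded balls of a fixed radius at most $1$, and volume $v_0$, about the vertices $o$ in $M$. Put $\theta=\beta v_0/700$. Choose $r$, and then $\eta$, so that the hull of a plump tetrahedron has volume at most $\theta$ outside the ball of radius $r-1$ about its center. By Lemma \ref{volume}(2), tetrahedra that are not plump have deficiency at least some $\delta_1>0$ depending only on $\eta$.

The balls at the empty cubes are covered by hulls, so
\[
v_0\cdot\#\{\mbox{empty cubes}\}\le\theta\,|T|+v_3D(T)/\delta_1 .
\]
We have $c\ge R^2q^2N$. By (\ref{vol}) and (\ref{budget}), the right side is at most $7\theta c$ when $R$, and then $q$, is large. Thus at most a fraction $\beta/100$ of all corners belong to empty cubes. The number of boxes with an empty web is then at most
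\[
12\cdot\frac{\beta}{100}\,(q+1)^2N\le\frac\beta2\,q^2N.
\]

A defective cube makes at most two triangles dirty. By Lemma \ref{defects} and (\ref{budget}), at most $8CC_0q^2N/R$ boxes have $R/4$ or more dirty triangles. Neither $C$ nor $C_0$ depends on $R$, so this too is at most $\frac\beta2q^2N$ for large $R$.
\end{proof}

We now fix $r$, $\eta$ and $R$ as in this lemma, for
\[
\beta=\frac{\gamma}{20\,(3+2^p)}.
\]
This also fixes $\omega$.

\begin{lemma}\label{positive}
$\omega\ge1$.
\end{lemma}

\begin{proof}
Suppose $\omega\le0$, and let $G$ be a triangle. Then $D(T)=o(q^2)$ by Proposition \ref{upper} and (\ref{vol}), so there are $o(q^2)$ defective cubes. There are at most $3\beta q^2<q^2/10$ bad boxes. For large $q$, one of the $q^2/5$ windows therefore has only good boxes and no dirty triangle, in all three layers. All cubes over this window are crystalline, with a single phase in each layer. The cubes at its three switches show that the three phases are pairwise different, which is impossible.
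\end{proof}

\begin{proposition}\label{lower}
For large $q$,
\[
\Delta(M)\ge\frac{\vol M}{v_3}+\omega\left(\frac{q^2}{5}\uc(G)-\frac{\gamma}{20}\,q^2N-2^pqN\right).
\]
\end{proposition}

\begin{proof}
Let $B\le\beta q^2N$ be the number of bad boxes. The argument has four steps.

\medskip\noindent{\em Step 1: Reading off cuts.} Call a switch {\em frustrated} if its two boxes are good and have the same phase. Fix a window. Let $x_u$ be the common phase of its five boxes in layer $u$ if they are all good, and arbitrary otherwise. At least $\uc(G)$ edges have $x_u=x_v$. Each gives a frustrated switch in this window, with at most three exceptions for each bad box. So there are at least $\frac{q^2}{5}\uc(G)-3B$ frustrated switches.

\medskip\noindent{\em Step 2: Finding the fences in $T$.} For each frustrated switch choose a radius whose ring is clean in both boxes. Let $S$ be the union of the corresponding fences.

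Remove a small ball about each vertex of $T$, thereby truncating its tetrahedra. Define a map $\iota$ by sending each truncated tetrahedron of a crystalline cube to the truncated tetrahedron of $T$ that matches its model. By Definition \ref{crystalline}, $\iota$ preserves face gluings and orientation, and it sends different tetrahedra to different tetrahedra. All tetrahedra around a face or an edge in the squares of $S$ lie over a chosen ring. So $T$ makes no further identifications on these faces and edges, and $\iota$ embeds the union of the truncated squares of $S$.

The boundaries of the disks of $S$ go to disjoint {\em circles} on the spheres bounding the removed balls. Capping the circles with disjoint disks inside the balls extends $\iota$ to an embedding of $S$ in $M$.

Matching is defined in $\HH$ and is equivariant. So on the squares $\iota$ has an equivariant lift, and moving along geodesics gives a homotopy to the inclusion. The homotopy extends over the disks because $\pi_2M=0$. By Lemmas \ref{isotopy} and \ref{fences}, there is an orientation-preserving homeomorphism $g$ of $M$ such that $g\circ\iota$ is the inclusion of $S$.

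For each chosen chamber $X$ put $X'=g^{-1}(X)$. This is a union of truncated tetrahedra of $T$ and of parts of the balls. Since $g$ and $\iota$ preserve orientation, $\iota$ takes the outer side of each fence to the outer side of $\partial X'$.

\medskip\noindent{\em Step 3: Controlling the vertices.} Cut the spheres along the circles. Call a resulting piece {\em inner} if it lies in some $X'$, and {\em outer} otherwise. Call a frustrated switch {\em tame} if each inner piece of its $X'$ has at most one boundary circle. We claim that at most $2^p(B+qN)$ frustrated switches are not tame.

The good boxes form at most $B+qN$ maximal runs of consecutive boxes in the rows of the layers. Fix a run in layer $u$ and a pipe $(u,e)$. In each box of the run take a clean ring, namely the chosen one if there is one. The outer halves of the rings of consecutive boxes are joined by part of a common clean strip. Together these triangles form a region on the tube of $(u,e)$ that is connected through edges and lies outside the disks of $S$. The map $\iota$ sends this region into a single outer piece. Hence at most $2^p(B+qN)$ outer pieces have a boundary circle.

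Every circle separates its sphere. So the graph whose nodes are the pieces and whose edges are the circles is a forest, and each edge joins an inner piece to an outer one. In such a forest, the inner nodes of degree at least two are no more numerous than the outer nodes of positive degree. This proves the claim.

\medskip\noindent{\em Step 4: Undoing the tame switches.} Consider a tame switch with chosen radius $k$. Each part of a ball in $X'$ is either a whole ball or a half-ball, bounded by a disk of the sphere and a capping disk. So the tetrahedra in $X'$, with their corners restored, form a triangulation of $X'$. Through $g$ it becomes a triangulation of $X_k$ with the same phase on both fences. Its size is therefore at least $2y_k+\omega_k\ge2y_k+\omega$.

Replace it by two copies of the standard triangulation of $Y_k$ in this phase, one on each fence. In the vertex links this replaces disks by disks. Do so at all tame switches. Since $g\circ\iota$ is the inclusion, the result $T'$ triangulates the manifold obtained from $M$ by undoing these switches. That manifold is hyperbolic and has the volume of $M$. By Lemma \ref{volume}(1), applied to its components,
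\[
\vol M/v_3\le|T'|\le|T|-\omega\cdot\#\{\mbox{tame switches}\}.
\]
By Steps 1 and 3 there are at least $\frac{q^2}{5}\uc(G)-(3+2^p)B-2^pqN$ tame switches. Since $\omega>0$ and $(3+2^p)B\le\gamma q^2N/20$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given an instance $(G,m)$ of (\ref{gap}), put $A=5c+\omega q^2m/5$. By Propositions \ref{upper} and \ref{lower}, equation (\ref{vol}) and Lemma \ref{positive}, we can fix $q$, independently of the instance, so large that $\gamma q^2\ge 40$ and
\begin{align*}
\uc(G)\le m&\quad\Longrightarrow\quad\Delta(M)\le A+\gamma q^2N/40,\\
\uc(G)\ge m+\gamma N&\quad\Longrightarrow\quad\Delta(M)\ge A+\gamma q^2N/8.
\end{align*}
Let $K=\lceil A+\gamma q^2N/40\rceil$. In the first case $\Delta(M)\le K$, and in the second $\Delta(M)\ge K+N$. All parameters are now absolute constants, so $K$ is at most a constant multiple of $N$. Hence $K+N>(1+\varepsilon)K$ for a constant $\varepsilon>0$.

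It remains to output $M$. Fix one triangulation of $P_w$ that is the barycentric subdivision on every facet. Gluing $2^pN$ copies of it by rules (1) and (2) gives a triangulation of $M$ in polynomial time.
\end{proof}

\section{Related Problems and Conclusions}\label{conclusions}

\begin{proof}[Proof of Corollary \ref{maincoro}]
An exact algorithm, or one with approximation ratio $1+\varepsilon$, would separate the two cases of Theorem \ref{main}. This gives (1). For a closed orientable irreducible manifold other than $S^3$, $\mathbb{RP}^3$ and $L(3,1)$, Matveev's complexity equals $\Delta(M)$ and is attained by a one-vertex triangulation \cite[Chapter 2]{Mat}. This applies to closed orientable hyperbolic manifolds, which gives (2).
\end{proof}

\noindent{\bf Remarks:}

1) Some constants of the transformation come from compactness arguments, and $\omega$ from an optimization problem that we do not solve. They are finitely many fixed numbers, which is all that NP-hardness requires. The proof gives no numerical value for $\varepsilon$.

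2) The hardness does not come from recognizing the manifold or finding its geometry. The logical manifolds have explicit hyperbolic structures, and all of them cover a single compact orbifold, the quotient of $\HH$ by the symmetry group of the tiling by copies of $\widetilde P_w$.

3) The polytope problem of \cite{BDR} lies in NP. We do not claim this for manifolds, where the obvious certificate would have to include a proof that two triangulations describe the same manifold.

4) Our triangulations are not simplicial complexes. We leave open the complexity of finding a smallest simplicial triangulation of a closed $3$-manifold, and that of finding a smallest triangulated ball with a given boundary, the quantity studied in \cite{STT}. We also do not know whether $\Delta(M)$ can be approximated within any constant factor in polynomial time.

\end{document}
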